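\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\HH}{\mathcal H}
\newcommand{\CC}{\mathcal C}
\newcommand{\FF}{\mathcal F}
\newcommand{\PP}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\II}{\mathbf I}
\newcommand{\bx}{\mathbf x}
\newcommand{\la}{\mathsf a}
\newcommand{\ep}{\epsilon}
\newcommand{\uep}{\underline\epsilon}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[The simple root pressure metric at infinity]{Strata at infinity and unboundedness for the simple root pressure metric}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Hitchin component of a closed surface with its simple root pressure metric. In every rank, we show that the cusped Hitchin components of pinched surfaces are disjoint strata of the metric completion, and that the completion induces on them the cusped pressure metrics of Bray, Canary, Kao and Martone. For $\mathsf{PSL}(3,\R)$ we prove a uniform gradient bound for simple root lengths. We deduce that almost every ray of cubic differentials goes infinitely far from the Fuchsian locus, so the metric has infinite diameter even modulo the mapping class group.
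\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

In this paper we study the simple root pressure metric at infinity on the Hitchin component $\HH_d(S)$ of a closed oriented surface $S$ of genus at least two. We show that the cusped Hitchin components of the surfaces obtained by pinching $S$ are strata of the metric completion, and that they inherit their own pressure metrics from it. When $d=3$ we also determine that the metric is unbounded.

The model for the first result is Masur's description \cite{masur} of the Weil--Petersson metric near noded surfaces. Bray, Canary, Kao and Martone \cite{BCKM} constructed pressure metrics on cusped Hitchin components, with the stated long-term goal of recovering them as induced metrics on strata of the completion. The problem of describing the completion was posed in \cite[Problem 5]{BCS}, and Canary \cite{canary} lays out a conjectural picture.

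The pressure form is an asymptotic variance, and the usual estimates for it break down as a representation degenerates, because the flow mixes more and more slowly. We rewrite the form as an integral of squares of derivatives of explicit projective invariants. No cancellation occurs in this integral, so it yields lower bounds as well as upper bounds.
\smallskip

We now state the results. Let $d\ge3$, and let $\lambda_1>\dots>\lambda_d$ be the logarithms of the moduli of the eigenvalues of $\rho(\gamma)$. We write
$$\ell^k_\rho(\gamma)=\lambda_k-\lambda_{k+1},\qquad \ell_\rho=\ell^1_\rho,\qquad \ell^H_\rho(\gamma)=\lambda_1-\lambda_d.$$
Let $\PP=\PP^{\alpha_1}$ be the pressure metric associated to $\ell$, and let $\overline\HH_d(S)$ be the metric completion of $(\HH_d(S),\PP)$.

If $\CC$ is a multicurve and $S_1,\dots,S_m$ are the components of $S\setminus\CC$, the \emph{stratum} of $\CC$ is the product $\HH_\CC=\prod_j\HH_d(S_j)$ of cusped Hitchin components. The \emph{augmented Hitchin component} $\widehat\HH_d(S)$ is the disjoint union of all strata, including $\HH_\emptyset=\HH_d(S)$. A sequence $\rho_n\in\HH_d(S)$ \emph{converges to} $\eta=(\eta_j)\in\HH_\CC$ if the restriction of $\rho_n$ to each $\pi_1(S_j)$ converges to $\eta_j$ up to conjugacy. Let $\PP_j$ be the simple root pressure metric of \cite{BCKM} on $\HH_d(S_j)$. Let $V_j(\eta_j)$ be the volume of the simple root flow of $\eta_j$ with respect to its Liouville current (see Section \ref{liouville}). We put
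$$\PP_\CC=\frac{\sum_jV_j\,\PP_j}{\sum_jV_j}.$$

\begin{theorem}\label{strata}
For every $d\ge3$ there is a mapping class group equivariant injection $\iota:\widehat\HH_d(S)\to\overline\HH_d(S)$ which extends the identity and has the following properties.
\begin{enumerate}
\item The restriction of $\iota$ to each stratum $\HH_\CC$ is a topological embedding, and the length metric induced on its image is the Riemannian distance of $\PP_\CC$.
\item If $\rho_n\in\HH_d(S)$ converges to $\iota(\eta)$ in the pressure metric, then $\rho_n$ converges to $\eta$.
\item Conversely, if $\rho_n$ converges to $\eta\in\HH_\CC$ and
\begin{equation}\label{tame}
\ell^H_{\rho_n}(c)\,\big(\log\ell^k_{\rho_n}(c)\big)^2\to0\qquad\text{for all }c\in\CC\text{ and all }k,
\end{equation}
then $\rho_n$ converges to $\iota(\eta)$ in the pressure metric.
\end{enumerate}
\end{theorem}

If $S\setminus\CC$ is connected, then $\PP_\CC$ is exactly the metric of \cite{BCKM}. When $d=3$, the weights $V_j$ are constants proportional to $|\chi(S_j)|$ (Lemma \ref{constant}), so every stratum is a Riemannian product, as in Masur's theorem. Condition \eqref{tame} holds whenever the simple root lengths of each pinched curve are polynomially comparable, and it places no restriction on the gluing parameters. We have not been able to remove it. The theorem makes no assertion about the surjectivity of $\iota$.

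The remaining results are global, and concern the space $\HH_3(S)$ of convex projective structures. The first is an analogue of Wolpert's bound \cite{wolpert} for Weil--Petersson gradients of length functions. The point is that the constant depends on neither $\rho$ nor $\gamma$.

\begin{theorem}\label{gradient}
Given $0<L_0<L_1$, there is $C=C(L_0,L_1,S)$ with the following property. If $\rho\in\HH_3(S)$ and $\gamma\in\pi_1(S)$ is primitive, with $L_0\le\ell^1_\rho(\gamma)\le L_1$ and $\ell^1_\rho(\gamma)\le\ell^2_\rho(\gamma)$, then the pressure gradient of $\ell^1(\gamma)$ at $\rho$ has norm at most $C$.
\end{theorem}

Labourie \cite{labourie-cubic} and Loftin \cite{loftin} parametrize $\HH_3(S)$ by pairs consisting of a complex structure and a holomorphic cubic differential. We call a cubic differential $q$ \emph{generic} if it is not the cube of an abelian differential and is not real along any saddle connection. If $q$ is not a cube, then $e^{i\theta}q$ is generic for all but countably many $\theta$.

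\begin{theorem}\label{unbounded}
Let $q$ be a generic cubic differential, and let $\rho_s\in\HH_3(S)$ correspond to $sq$. Then the $\PP$-distance from $\rho_s$ to the Fuchsian locus tends to infinity as $s\to\infty$. In particular, $\HH_3(S)$ and $\HH_3(S)/\mathrm{Mod}(S)$ have infinite diameter.
\end{theorem}

Bridgeman, Canary and Sambarino \cite[Problem 6]{BCS} asked whether the Fuchsian locus is coarsely dense. Canary \cite{canary} conjectured that it is not for the spectral radius pressure metric, and raised the same question for $\PP$. Theorem \ref{unbounded} answers the latter question when $d=3$. We do not know whether it extends to $d\ge4$.

\subsection*{Historical remarks}
Pressure metrics on Hitchin components were introduced by Bridgeman, Canary, Labourie and Sambarino \cite{BCLS}, who defined $\PP$ and related it to the Liouville current in \cite{BCLS2}. Kao \cite{kao} treated punctured surfaces when $d=2$. The closest earlier work on the geometry at infinity is that of Blayac, Hamenst\"adt, Marty and Monti \cite{BHMM}, who study pressure metrics defined by Finsler norms on the symmetric space. For those metrics they show that grafting rays have finite length, and that distinct points of Loftin's augmented space can become equal in the completion. They ask whether the diameter is finite. Theorems \ref{strata} and \ref{unbounded} show that the simple root metric behaves much more like the Weil--Petersson metric.

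Several of our tools are borrowed. The coding is a version of the continued fraction coding \cite{series}. That the variance of a normalized potential is a Fisher information is standard, see \cite{GKLM}. Lemma \ref{triple} is a form of the tropical rank condition studied by Reid \cite{reid-currents}. The proof of Theorem \ref{unbounded} follows the pattern of the Kobayashi--Luo argument that the curve complex is unbounded, see \cite{MM}.

\section{Background}

\subsection{Hitchin representations and the pressure metric}
Let $\Gamma\subset\mathsf{PSL}(2,\R)$ be a torsion-free lattice. A representation $\rho:\Gamma\to\mathsf{PSL}(d,\R)$ is \emph{Hitchin} if there is a continuous, positive, equivariant map $\xi=(\xi^1,\dots,\xi^{d-1})$ from $\partial\mathbb H^2$ to the space of flags. We work up to conjugacy in $\mathsf{PGL}(d,\R)$.

We use the following facts from \cite{labourie,FG,BCLS,CZZ}. Hyperbolic elements have loxodromic image and parabolic elements have regular unipotent image. The function $\ell_\rho$ is bounded above and below by multiples of hyperbolic length. For each $x$, the flag $\xi(x)$ depends analytically on $\rho$.

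The set $R_T$ of hyperbolic conjugacy classes with $\ell_\rho\le T$ has cardinality $e^{T+o(T)}$, by \cite{PS,CZZ2}. The pressure intersection
$$\II(\rho,\eta)=\lim_{T\to\infty}\frac1{\#R_T}\sum_{[\gamma]\in R_T}\frac{\ell_\eta(\gamma)}{\ell_\rho(\gamma)}$$
is analytic and attains its minimum $1$ on the diagonal. The Hessian $\PP$ of $\II(\rho,\cdot)$ at $\rho$ is positive definite, see \cite{BCLS2} and \cite[Theorems 1.2 and 1.4]{BCKM}. We write $\|v\|_\PP$ for the norm of a tangent vector $v$, and $vf$ or $\dot f$ for the derivative of a function $f$ along $v$.

\subsection{The Liouville current}\label{liouville}
For $y\in\partial\mathbb H^2$, choose covectors $\phi_y,\psi_y$ such that $\ker\phi_y=\xi^{d-1}(y)$ and $\ker\phi_y\cap\ker\psi_y=\xi^{d-2}(y)$, and put $\Phi_y=\phi_y\wedge\psi_y$. We let $x$ stand also for a vector spanning $\xi^1(x)$.

A geodesic is a pair $(y,x)$ consisting of a backward and a forward endpoint. A \emph{box} is a product of two disjoint closed arcs. The \emph{Liouville current} is the invariant measure on geodesics given by
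$$\omega\big([y,y']\times[x,x']\big)=\log\frac{\phi_y(x)\,\phi_{y'}(x')}{\phi_y(x')\,\phi_{y'}(x)}$$
for $y,y',x,x'$ in cyclic order. When $\Gamma$ is cocompact, $\ell^H_\rho$ is a fixed multiple of the intersection number with $\omega_\rho$, see \cite[Theorem 1.3]{BCLS2}.

The function $u_y=\psi_y/\phi_y$ is strictly monotone on $\partial\mathbb H^2\setminus\{y\}$ and is well defined up to an affine map. It gives each arc not containing $y$ a length
\begin{equation}\label{length}
\big|[x,x']\big|_y=|u_y(x)-u_y(x')|=\left|\frac{\Phi_y(x\wedge x')}{\phi_y(x)\phi_y(x')}\right|,
\end{equation}
which is well defined up to scale. If $y$ is the repelling fixed point of $\gamma$, then $|\gamma I|_y=e^{-\ell(\gamma)}|I|_y$.

\begin{lemma}\label{conditional}
If $I'\subset I$, then $\omega(dy\times I')=\dfrac{|I'|_y}{|I|_y}\,\omega(dy\times I)$ on the complement of $I$.
\end{lemma}

\begin{proof}
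In a basis adapted to $\xi(y)$ and a second flag of the limit curve, $\xi(y')$ is obtained from $\xi(y)$ by a unipotent triangular matrix. Up to signs this matrix is totally positive, and it tends to the identity as $y'\to y$. Its $2\times2$ minors give $|u_{1j}|\le|u_{12}u_{2j}|$ for $j\ge3$. So we may normalize $\phi_{y'}=\phi_y+\delta(\psi_y+o(1))$ with $\delta\to0$. Then $\omega([y,y']\times I')=|\delta|(|I'|_y+o(1))$, and the lemma follows by differentiation of measures.
\end{proof}

The triples consisting of a geodesic $(y,x)$ and a choice of scale for $|\cdot|_y$ form an $\R$-bundle over the space of geodesics. Its quotient by $\Gamma$ is the \emph{simple root flow}, with periods $\ell_\rho$. We let $\langle\omega_\rho,\ell_\eta\rangle$ be the volume of the flow of $\eta$ for $\omega_\rho\otimes dt$, and put $V(\rho)=\langle\omega_\rho,\ell_\rho\rangle$. When $\Gamma$ is cocompact, this is the usual pairing of a current with a length function, which is linear in the length function.

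\subsection{Positive matrices}
A \emph{chord} $e$ is a co-oriented geodesic. Let $J_e$ and $I_e$ be the arcs behind it and in front of it, and write $e\le e'$ if $I_{e'}\subset I_e$. If $z,z'$ are the left and right endpoints of $e$, choose a basis $b_i\in\xi^i(z)\cap\xi^{d-i+1}(z')$ in which the interior points of $I_e$ have positive coordinates. Let $M(e,e')$ be the matrix, scaled to have determinant $1$, whose columns express the basis of $e'$ in the basis of $e$.

For $e<e'$, positivity of $\xi$ has the following consequences \cite{FG}. If $e$ and $e'$ have no common endpoint, then all minors of $M=M(e,e')$ are positive. If they have one, then $M$ is triangular and all minors not forced to vanish are positive. For $y\in J_e$, the coordinates of $\phi_y$ and $\Phi_y$ at $e$ may be taken non-negative, and the coordinates at $e'$ are obtained by right multiplication by $M$ and $\Lambda^2M$.

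An invertible non-negative matrix does not expand the Hilbert metric of the positive orthant. By Birkhoff's theorem \cite[Chapter 3]{seneta}, a positive matrix contracts it by the factor $\tanh(\Delta/4)$, where $\Delta$ is the largest logarithm of a cross ratio of its entries. For $M=M(e,e')$ we have
\begin{equation}\label{boxmass}
\Delta=\log\frac{M_{11}M_{dd}}{M_{1d}M_{d1}}=\omega(J_e\times I_{e'}).
\end{equation}
The contraction factor bounds the ratio of the second eigenvalue to the first. So if $e_0<\dots<e_n=\gamma e_0$ have distinct endpoints, then
\begin{equation}\label{hopf}
e^{-\ell(\gamma)}\le\prod_{i=1}^n\tanh\Big(\tfrac14\,\omega(J_{e_{i-1}}\times I_{e_i})\Big).
\end{equation}

\subsection{Coordinates}
Fix a non-empty oriented multicurve $\CC$ and an ideal triangulation of each $S_j$. Spin the triangulations around each $c\in\CC$ in the direction of $c$, on both sides. This gives a maximal lamination of $S$. We call the lifts of its non-closed leaves \emph{edges}. Every endpoint of an edge is the attracting fixed point of a conjugate of some $c\in\CC$. We normalize the basis of a co-oriented edge so that $\sum b_i$ represents the third vertex of the triangle in front of it.

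The logarithms of the Fock--Goncharov coordinates \cite{FG} of the $S_j$ form a vector $\bx$. The matrices $M(e,e')$ for two sides of a triangle are analytic functions of $\bx$. The logarithms of the eigenvalues of the boundary holonomies are linear in $\bx$. Let $X$ be the vector space on which they agree on the two sides of each $c$, and let $\lambda^c\in\R^d$ be their common value. Let $X^+\subset X$ be the open cone where all simple roots $\alpha_k(\lambda^c)$ are positive, and let $X^0$ be the subspace where all $\lambda^c$ vanish.

Then $X^0=\HH_\CC$, see \cite{FG} and \cite[Theorem 9.2]{CZZ}. Bonahon and Dreyer \cite{BD} show that $\bx\in X^+$ and $d-1$ gluing parameters for each $c$ are analytic coordinates on $\HH_d(S)$. A regular unipotent element preserves only one flag, so $\rho_n$ converges to $\eta\in\HH_\CC$ if and only if $\bx(\rho_n)\to\bx(\eta)$.

We normalize the gluing parameters as follows. Fix edges $e<e'$ on opposite sides of the axis of $c$, both with left endpoint $c^+$. The matrices $A=M(e,c^{-1}e)$ and $A'=M(c^{-1}e',e')$ are upper triangular, with diagonals $e^{-\lambda^c}$ and $e^{\lambda^c}$. The unipotent matrices
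$$U=\lim A^ne^{n\lambda^c},\qquad U'=\lim e^{-n\lambda^c}A'^n$$
depend only on $\bx$, and they pass to eigenbases of $\rho(c)$. So there is a traceless diagonal matrix $\tau^c$ such that
\begin{equation}\label{glue}
M(e,c^ne')=U\,e^{\tau^c+n\lambda^c}\,U'\qquad(n\in\mathbb Z).
\end{equation}
It differs from the parameter of \cite{BD} by an analytic function of $\bx$, so $(\bx,\tau)$ are coordinates on $\HH_d(S)$. Reversing a co-orientation reverses the basis, changes signs, and rescales it by positive analytic functions on $X$. So for the opposite co-orientations \eqref{glue} holds with lower triangular matrices, with $-\tau^c-n\lambda^c$ in reverse order, and with an extra positive diagonal factor analytic on $X$. That case is treated in the same way throughout.

In Sections \ref{formula-section}--\ref{lower}, $\bx$ ranges over a compact set $\mathcal K\subset\overline{X^+}$. Constants implied by $\lesssim$ and $\asymp$ depend on $\mathcal K$ but \emph{not on $\tau$}. We put
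$$\ep_c=\max_k\alpha_k(\lambda^c),\qquad\uep_c=\min_k\alpha_k(\lambda^c).$$
The norm $\|M\|$ of a matrix is the sum of the absolute values of its entries.

\section{A formula for the pressure form}\label{formula-section}

\subsection{The coding}
We treat $\HH_d(S)$ and the cusped components $\HH_d(S_j)$ together. We discard the null set of geodesics which share an endpoint with a leaf. Any other geodesic turns around one vertex of each triangle it crosses. A \emph{run} is a maximal block of consecutive triangles in which it turns around the same vertex. A closed leaf is always crossed in the middle of a run, so the runs form a bi-infinite sequence, turning alternately left and right.

A \emph{state} is a pair of co-oriented edges $\sigma=(f,e)$, with $f<e$, separated by exactly two triangles with opposite turns. Its box is $J_f\times I_e$. A geodesic passes through one state at each change of run. A \emph{letter} $\la$ is the $\Gamma$-orbit of a pair of consecutive states $(f,e),(f',e')$. Its box is $J_f\times I_{e'}$ and its matrix is $F=M(e,e')$. A letter is \emph{crossing} if its run crosses a closed leaf, and \emph{internal} otherwise.

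For a fixed state, the arcs $I_{e'}$ of the following states tile $I_e$ up to a countable set, and similarly backwards. So the union of the boxes of the finitely many states modulo $\Gamma$ is a two-sided Markov shift. The point $y$ records the past $\dots\la_{-2}\la_{-1}$, and $x$ records the future $\la_0\la_1\dots$. The shift is irreducible because the geodesic flow is transitive, and $\omega$ gives a finite invariant measure $m$ on it. By Lemma \ref{conditional}, the conditional probability of the letter $\la$ given the past is
\begin{equation}\label{g}
g(\la|y)=\frac{|I_{e'}|_y}{|I_e|_y}=\frac{(\Phi\,\Lambda^2F)_{1d}}{\Phi_{1d}}\cdot\frac{\phi_1}{(\phi F)_1}\cdot\frac{\phi_d}{(\phi F)_d},
\end{equation}
where $\phi$ and $\Phi$ are the coordinates of $\phi_y$ and $\Phi_y$ at $e$. For a tangent vector $v$, define
$$\FF(v)=\int\big(v\log g(\la_0|y)\big)^2\,dm,$$
where $y$ is held fixed in the derivative. The size and the cost of a letter are
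$$r(\la)=\frac{\|\Lambda^2F\|}{\|F\|^2},\qquad
\kappa(\la,v)=\inf_{\varsigma\in\R}\left(\frac{\|vF-\varsigma F\|}{\|F\|}+\frac{\|v\Lambda^2F-2\varsigma\Lambda^2F\|}{\|\Lambda^2F\|}\right).$$

\begin{lemma}\label{distortion}
We have $g(\la|y)\asymp m(\la)\asymp r(\la)$. There is $\theta<1$ such that, if $y$ and $y'$ are pasts of the same state with the same last $n\ge0$ letters, then $|\log g(\la|y)-\log g(\la|y')|\lesssim\theta^n$.
\end{lemma}

\begin{proof}
For a state $(f,e)$, the matrix $M(f,e)$ is totally positive and ranges over a compact set. So the coordinates of $\phi$ are mutually comparable, and so are those of $\phi F$. Hence $(\phi F)_i\asymp\|\phi\|\|F\|$ for every $i$. The same holds for $\Phi$, and \eqref{g} gives $g\asymp r$. Since each state has mass $\asymp1$, also $m(\la)\asymp r(\la)$.

The product of the matrices of two consecutive letters is a totally non-negative matrix times some $M(f,e)$. So it contracts the Hilbert metrics on $\R^d$ and $\Lambda^2\R^d$ by a definite factor. Finally, the logarithm of each factor in \eqref{g} is $1$-Lipschitz in $[\phi]$ or $[\Phi]$.
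\end{proof}

Every state starts two internal letters with $g\asymp1$, so $-\log g\gtrsim1$. The scales at which $|I_e|_y=1$ therefore cut out a fundamental domain for the flow, and
\begin{equation}\label{volume}
\langle\omega_\rho,\ell_\eta\rangle=-\int\log g_\eta\,dm_\rho,\qquad V\gtrsim1.
\end{equation}

\subsection{Estimates for letters}
The letters fall into finitely many families, each indexed by a winding number $n$ about some $c\in\CC$. In an internal family $F=A^nQ$ with $n\ge0$, where $A$ is the triangular matrix of one turn around $c$. In a crossing family $F=QUe^{\tau^c+n\lambda^c}U'Q'$ with $n\in\mathbb Z$. Here $Q$ and $Q'$ are fixed products of triangle matrices and their inverses. They change $r$ by a bounded factor, and $\kappa$ by a bounded factor and an error $O(|\dot\bx|)$, so we ignore them.

We order the $k$-element subsets $H\subset\{1,\dots,d\}$ componentwise, and write $\mu_H=\sum_{i\in H}\mu_i$ for $\mu\in\R^d$. Only $k=1,2$ will be needed.

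\begin{lemma}\label{internal}
In an internal family, with $s=\alpha_1(\lambda^c)$ or $s=\alpha_{d-1}(\lambda^c)$ according to the family,
$$r\lesssim(1+n)^{-2}e^{-ns/2},\qquad\kappa\lesssim|\dot\bx|+n|\dot\lambda^c|.$$
\end{lemma}

\begin{proof}
After transposing or reversing the basis, $A$ is upper triangular with diagonal $e^{\mu_1}\ge\dots\ge e^{\mu_d}$, and $s=\mu_1-\mu_2$. The entries of $\Lambda^kA^n$ are sums of terms
\begin{equation}\label{terms}
w\exp\Big(\sum_in_i\mu_{H_i}\Big),\qquad H_0<\dots<H_p,\quad n_0+\dots+n_p=n-p,
\end{equation}
where $w\asymp1$ is a product of $p\le2d$ off-diagonal entries of $\Lambda^kA$. This gives the bound on $\kappa$.

For the bound on $r$ we may assume $n\ge2d$. Put $\beta(t)=\min(n,1/t)$, which is comparable to $\sum_{i\le n/2d}e^{-it}$ and to $\sum_{i\le n}e^{-it}$ for bounded $t\ge0$. The chain $1<\dots<d$ gives
$$\|A^n\|\gtrsim e^{n\mu_1}\prod_{j\ge2}\beta(\mu_1-\mu_j).$$
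Every chain of pairs lies in a maximal one. A maximal chain raises the larger element to $j$, and the smaller element to $j-1$, once for each $j\ge3$. In both cases the pair $H$ reached satisfies $\mu_1+\mu_2-\mu_H\ge\mu_2-\mu_j$. Hence
$$\|\Lambda^2A^n\|\lesssim e^{n(\mu_1+\mu_2)}\prod_{j\ge3}\beta(\mu_2-\mu_j)^2.$$
Since $\beta(t)\le(1+ns)\beta(t+s)$ for $t\ge0$, we get $r\lesssim n^{-2}(1+ns)^{2d-2}e^{-ns}$.
\end{proof}

\begin{lemma}\label{crossing}
In a crossing family, put $D=\tau^c+n\lambda^c$ and $\lambda_{ij}=\lambda^c_i-\lambda^c_j$.
\begin{enumerate}
\item $\Lambda^kF=\sum_He^{D_H}W_H$, where the non-negative matrices $W_H$ depend only on $\bx$ and satisfy
$$\ep_c^{-k(d-k)}\lesssim\|W_H\|\lesssim\uep_c^{-k(d-k)},\qquad\frac{\|vW_H\|}{\|W_H\|}\lesssim|\dot\bx|+\max_i|v\log\alpha_i(\lambda^c)|.$$
\item There are real numbers $n_{ij}$, independent of $n$, such that
$$r\lesssim\sum_{i<j}\lambda_{ij}^2e^{-\lambda_{ij}|n-n_{ij}|}.$$
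In particular, $r\lesssim\ep_c^2$ and $\sum_nr^{3/4}\lesssim\ep_c^{1/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $W_H$ be the product of column $H$ of $\Lambda^kU$ and row $H$ of $\Lambda^kU'$. Solving $AU=Ue^{-\lambda^c}$ recursively gives
$$(\Lambda^kU)_{H_0H}=\sum_{H_0<\dots<H_p=H}\ \prod_{i<p}\frac{(\Lambda^kA)_{H_iH_{i+1}}}{e^{-\lambda^c_H}-e^{-\lambda^c_{H_i}}},$$
and similarly for $U'$. Every term is positive, and every denominator is a smooth positive function times a non-empty sum of simple roots. The longest chain through $H$ has $k(d-k)$ steps. This proves (1).

Let $y$ and $z$ be the right endpoints of the edges $e$ and $e'$ in \eqref{glue}. After a bounded shift of $n$, the box of the letter lies in a translate of $[y,cy]\times[c^nz,c^{n+1}z]$. The mass of this box is $\log\big(Z(n+1)Z(n-1)/Z(n)^2\big)$, where
$$Z(n)=\phi_y(\rho(c)^nz)=\sum_jU_{1j}U'_{jd}\,e^{D_j}$$
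is a sum of positive terms. If $p_j$ is the proportion of $Z(n)$ contributed by the $j$-th term, then the mass is
$$\log\Big(1+\sum_{i<j}p_ip_j(2\cosh\lambda_{ij}-2)\Big).$$
Finally, $p_ip_j\le\min(p_i/p_j,\,p_j/p_i)=e^{-\lambda_{ij}|n-n_{ij}|}$ for a suitable $n_{ij}$. Since $r\asymp m(\la)$, this proves (2).
\end{proof}

Near a fixed point of $\HH_d(S)$, these lemmas show that $r$ decays exponentially in $|n|$ and that $\kappa(\la,v)=O\big((1+|n|)|v|\big)$. Near a fixed point of $\HH_d(S_j)$, they show that $r=O(n^{-2})$ and $\kappa(\la,v)=O(|v|)$. In either case, the local bound for $\kappa/|v|$ has a finite exponential moment with respect to $m$. We call this \emph{local domination}.

\begin{lemma}\label{derivative}
Almost everywhere, $v\log g(\la_0|y)=\sum_{j\ge0}\delta_j$, where $\delta_j$ is the derivative obtained by varying only the matrix of $\la_{-j}$, and $|\delta_j|\lesssim\theta^j\kappa(\la_{-j},v)$. Consequently
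\begin{equation}\label{upper}
\FF(v)\lesssim\sum_\la r(\la)\,\kappa(\la,v)^2.
\end{equation}
\end{lemma}

\begin{proof}
Since $(\phi F)_i\asymp\|\phi\|\|F\|$, varying $F$ moves $[\phi F]$ with Hilbert speed $\lesssim\|vF-\varsigma F\|/\|F\|$, for any $\varsigma$. The same holds for $\Phi$. Later letters contract this speed, and $\log g$ is Lipschitz, which bounds $\delta_j$ for $j\ge1$. The bound on $\delta_0$ is immediate from \eqref{g}.

To obtain the series, replace $y$ by an endpoint of the edge $f$ of the state $N$ steps back, and apply the chain rule. By local domination, for almost every $y$ the resulting derivatives converge as $N\to\infty$, uniformly in nearby parameters. Finally, \eqref{upper} follows from the triangle inequality in $L^2$ and the invariance of $m$.
\end{proof}

\subsection{The formula}

\begin{theorem}\label{formula}
On $\HH_d(S)$ and on each $\HH_d(S_j)$, we have $\PP(v,v)=\FF(v)/V$.
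\end{theorem}

\begin{proof}
Let $\eta$ be close to $\rho$, and put $Q=\langle\omega_\rho,\ell_\eta\rangle/V(\rho)$. We first show that $\II(\rho,\eta)=Q$. For closed surfaces this is in \cite{BCLS2}, and the following argument covers both cases.

Apart from the powers of curves in $\CC$, hyperbolic conjugacy classes correspond to periodic sequences, and the sum of $-\log g_\eta$ over a period is $\ell_\eta$. The potential $\log g_\rho$ is locally H\"older, has pressure zero, and has the normalization of $m_\rho$ as its Gibbs state. By Lemmas \ref{internal} and \ref{crossing}, the pressure $P(s,t)$ of $s\log g_\rho+t\log g_\eta$ is finite near $(1,0)$. So it is analytic there, and by \eqref{volume} its gradient at $(1,0)$ is a negative multiple of $(1,Q)$. (See \cite[Section 2.6]{MU}; pass to a power of the shift if it is not mixing.)

Given $\delta>0$, take $t\ne0$ small and $s=1-tQ+|t|\delta/2$. Then $P(s,t)<0$, so $\sum e^{-s\ell_\rho(\gamma)-t\ell_\eta(\gamma)}$ converges. Using both signs of $t$, we see that only $O(e^{(1-|t|\delta/2)T})$ classes in $R_T$ satisfy $|\ell_\eta/\ell_\rho-Q|\ge\delta$. Since $\ell_\eta/\ell_\rho$ is bounded and $\#R_T=e^{T+o(T)}$, we get $\II(\rho,\eta)=Q$.

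Now let $\rho_t$ be a path tangent to $v$, and put $Y_t=\log(g_{\rho_t}/g_\rho)$. As $\sum_\la g_{\rho_t}(\la|y)=1$, we have $\int(e^{Y_t}-1)\,dm_\rho=0$. Therefore
$$V(\rho)\big(\II(\rho,\rho_t)-1\big)=\int\big(e^{Y_t}-1-Y_t\big)\,dm_\rho.$$
By Lemma \ref{derivative} and local domination, $|Y_t/t|$ is bounded by a function with a finite exponential moment. So the right side is $\frac12t^2\FF(v)+o(t^2)$.
\end{proof}

Differentiating $\sum_\la g=1$ shows that $v\log g$ has conditional mean zero given the past. So its values at different times are orthogonal, even when they are summed up to a stopping time. We use this repeatedly.

\section{The strata lie in the completion}\label{upper-section}

For $\eta\in\HH_\CC$, let $m_\eta$, $V(\eta)$ and $\FF_\eta$ be the sums of the corresponding objects for the $\eta_j$. By Theorem \ref{formula}, $\PP_\CC=\FF_\eta/V(\eta)$. We regard $w\in X^0$ as a tangent vector both to $\HH_\CC$ and, with $\dot\tau=0$, to $\HH_d(S)$. Lemmas \ref{internal} and \ref{crossing} give $\kappa(\la,w)\lesssim|w|$ for every letter.

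\begin{proposition}\label{limit}
Let $\rho\in\HH_d(S)\cup\HH_\CC$ vary so that $\bx(\rho)\to\bx(\eta)$, where $\eta\in\HH_\CC$. Then the masses of the words of any fixed length converge in $\ell^1$, $V(\rho)\to V(\eta)$, and $\FF_\rho(w)\to\FF_\eta(w)$ for $w\in X^0$.
\end{proposition}

\begin{proof}
By \eqref{boxmass}, the mass of an internal word and the total mass are continuous functions of $\bx$. Internal words carry all of $m_\eta$, so the first claim follows from Scheff\'e's lemma.

Each of the functions $\log g$ and $\delta_j$ depends on finitely many letters and on one pair $([\phi],[\Phi])$. For fixed internal letters, it is continuous in $\bx$ and in this pair. The pair is determined up to $O(\theta^N)$ by $\bx$ and the preceding $N$ letters, if these are internal. So the two integrals converge provided that the integrands are uniformly integrable. For $\FF(w)$ this holds because $|\delta_j|\lesssim\theta^j|w|$. For $V$, the contribution of a letter is $\lesssim r(1+|\log r|)\lesssim r^{3/4}$. This is $\lesssim n^{-3/2}$ in internal families, and sums to $O(\ep_c^{1/2})$ in crossing families.
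\end{proof}

Choose a complement to $X^0$ in $X$, and write $\bx=\bx^0+\bx^\perp$. Then $|\bx^\perp|\lesssim\ep:=\max_c\ep_c$. Assume that $\ep\le1$. The \emph{ray} of $\rho=(\bx,\tau)$ is the path
$$\rho^t=(\bx^0+t\bx^\perp,\,t\tau),\qquad0<t\le1.$$

\begin{proposition}\label{ray}
The ray of $\rho$ has length $\lesssim\sum_c\sqrt{\ep_c}\,\log(2/\uep_c)$. Its limit in $\overline\HH_d(S)$ depends only on $\bx^0$.
\end{proposition}

\begin{proof}
Let $E=t\,\partial_t$, so that $E\lambda^c=\lambda^c$, $E\tau^c=\tau^c$ and $|E\bx|\lesssim\ep$. For the first claim it suffices to prove
\begin{equation}\label{euler}
\FF(E)\lesssim\sum_c\ep_c\log^2(2/\uep_c)
\end{equation}
and to integrate against $dt/t$.

We use an elementary fact. Consider $N$ positive terms $w_ie^{-u_i}$ with $u_i\ge0$, and suppose that $u_1=0$ and $w_i\le Kw_1$. Then the mean of $u_i$, weighted by these terms, is $O(\log2KN)$. Indeed, a term with $u_i\ge2\log KN$ satisfies $u_iw_ie^{-u_i}\le w_1/N$.

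In an internal family, write each term \eqref{terms} as $we^{n\mu_{\rm top}-u}$, where $\mu_{\rm top}$ is $\mu_1$ or $\mu_1+\mu_2$. Its logarithmic derivative along $E$ is $n\mu_{\rm top}-u+O(\ep)$, and the number of terms is polynomial in $n$. Taking $\varsigma=n\mu_1$ gives $\kappa\lesssim ns+\log(2+n)$. We use this for $n>1/\ep_c$, and the bound $\kappa\lesssim\ep+n\ep_c$ otherwise. With Lemma \ref{internal} we obtain
$$\sum_nr\kappa^2\lesssim\ep^2+\ep_c\log^2(2/\ep_c).$$

In a crossing family, let $K=\ep_c/\uep_c$, and let $\Delta$ be the gap between the two largest entries of $D$. We have $ED=D$ and $\|EW_H\|\lesssim\|W_H\|$. Take $\varsigma=\max D_i$. The elementary fact and Lemma \ref{crossing}(1) give
\begin{equation}\label{gap}
\kappa\lesssim\Delta+\log2K,\qquad r\lesssim K^{2d-4}\ep_c^2e^{-\Delta}.
\end{equation}
So $\kappa\lesssim|\log(r/\ep_c^2)|+\log2K$. Since $r\lesssim\ep_c^2$, it follows that $r\kappa^2\lesssim\ep_c^{1/2}r^{3/4}\log^22K$. By Lemma \ref{crossing}(2), $\sum_nr\kappa^2\lesssim\ep_c\log^22K$. Now \eqref{upper} gives \eqref{euler}.

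Given two points with the same $\bx^0$, join their rays at time $t$ by a straight segment in the coordinates $(\bx,\tau)$. Allow constants to depend on the two points. Along the segment, all $\alpha_k(\lambda^c)$ are comparable to $t$, and $|\dot\bx|+|\dot\tau|=O(t)$. For internal letters, $r\lesssim(1+n)^{-2}e^{-tn/C}$ and $\kappa\lesssim t(1+n)$. For crossing letters, \eqref{gap} gives $r\lesssim t^2e^{-t|n|/C}$, and Lemma \ref{crossing}(1) gives $\kappa\lesssim1+t|n|$. So $\FF=O(t)$, and the length of the segment tends to $0$.
\end{proof}

For $\eta\in\HH_\CC$, we define $\iota(\eta)$ to be the common limit of the rays with $\bx^0=\bx(\eta)$. Translate a $C^1$ path in $X^0$ by $t\bx^\perp$, with $\tau=0$, and let $t\to0$. Proposition \ref{limit} and bounded convergence show that
\begin{equation}\label{lipschitz}
\dist\big(\iota(\eta),\iota(\eta')\big)\le\dist_{\PP_\CC}(\eta,\eta').
\end{equation}
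Proposition \ref{ray} and \eqref{lipschitz} give Theorem \ref{strata}(3). Condition \eqref{tame} makes no reference to coordinates, so $\iota$ is independent of all choices and is equivariant.

\section{Lower bounds near a stratum}\label{lower}

Fix $\eta\in\HH_\CC$, and let $\mathcal K$ be a compact neighborhood of $\bx(\eta)$ in $\overline{X^+}$. For a finite string $\mathbf w$ of internal letters starting at a state $\sigma$, put
$$\Psi_{\mathbf w}=m(\mathbf w)/m(\sigma).$$
By \eqref{boxmass}, this is an analytic function on $X$. Let $\mathcal E$ be the linear span of these functions and the constants.

\begin{proposition}\label{calibration}
\begin{enumerate}
\item For each $\Psi\in\mathcal E$ there is $C$ such that $|v\Psi|\le C\|v\|_\PP$ for all $v\in T_\rho\HH_d(S)$ with $\bx(\rho)\in\mathcal K$.
\item Given $w\in T_\eta\HH_\CC$ and $\delta>0$, there is $\Psi\in\mathcal E$ such that $w\Psi\ge(1-\delta)\|w\|_{\PP_\CC}$, and $|v\Psi|\le\|v\|_\PP$ whenever $\bx(\rho)$ is close enough to $\bx(\eta)$.
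\end{enumerate}
\end{proposition}

\begin{proof}
The shift mixes slowly between different subsurfaces, so we induce on a single state $\sigma$, lying in $S_j$. Write pasts of $\sigma$ as sequences of first return words $\gamma$. Let $G(\gamma|y)$ be the conditional probability of $\gamma$, which is a product of values of $g$. The operator
$$Pf(y)=\sum_\gamma G(\gamma|y)f(y\gamma)$$
preserves the normalized distribution $\pi$ of the past. We write $\E$ for expectation with respect to $\pi(dy)G(\gamma|y)$.

Call $f$ \emph{$K$-regular} if $|f(y)-f(y')|\le K\theta^n$ whenever $y$ and $y'$ end with the same $n\ge0$ return words. By Lemma \ref{distortion}, every $\log G(\gamma|\cdot)$ is $C$-regular, with $C$ depending only on $\mathcal K$. So $P$ sends positive functions with $a$-regular logarithm to functions with $(C+\theta a)$-regular logarithm. For large $a$, Birkhoff's cone argument (see \cite{liverani}) gives $\vartheta<1$, depending only on $\mathcal K$, such that
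\begin{equation}\label{decay}
\sup|P^kh-\pi(h)|\lesssim K\vartheta^k\qquad\text{for $K$-regular }h.
\end{equation}
For such $h$ put
$$f=\sum_{k\ge0}\big(P^kh-\pi(h)\big),\qquad\beta_h(y,\gamma)=f(y\gamma)-Pf(y).$$
Then $f-Pf=h-\pi(h)$ and $|\beta_h|\lesssim K$.

If $\mathbf w$ starts at $\sigma$, then $\Psi_{\mathbf w}=\pi(h_{\mathbf w})$. Here $h_{\mathbf w}$ is the indicator of the event that the last $N$ return words, taken together, begin with $\mathbf w$, and $N$ is the number of letters of $\mathbf w$ starting at $\sigma$. We call a linear combination $h$ of these indicators and constants a \emph{test function}.

\emph{Step 1: differentiating $\pi(h)$.} Along a path $\rho_t$ tangent to $v$, stationarity gives $\pi_t(h)-\pi_0(h)=\pi_0\big((P_t-P_0)f_t\big)$. By \eqref{decay}, $f_t\to f_0$ boundedly. For fixed $\rho$ the return time has an exponential tail, so local domination lets us divide by $t$ and pass to the limit:
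\begin{equation}\label{response}
v\,\pi(h)=\E[\beta_h\,v\log G].
\end{equation}
Write $v\log G=Y+Y'$, where $Y$ is the sum of $v\log g$ over the letters of $\gamma$ which start in $S_j$. Let $\FF_j(v)$ be the part of the integral $\FF(v)$ over the states in $S_j$. Orthogonality and Kac's formula give
$$m(\sigma)\,\E[Y^2]=\FF_j(v),\qquad m(\sigma)\,\E[Y'^2]=\FF(v)-\FF_j(v).$$
Since $m(\sigma)\asymp1$ and $V\lesssim1$, this proves (1).

\emph{Step 2: letting $\bx(\rho)\to\bx(\eta)$.} By Scheff\'e's lemma, the law of any fixed number of consecutive return words converges in total variation. With $\bar h=h-\pi(h)$ we have
$$\E[\beta_h^2]=\pi(\bar h^2)+2\sum_{k\ge1}\pi(\bar h\,P^k\bar h),$$
so \eqref{decay} shows that $\E[\beta_h^2]\to\E_\eta[\beta_h^2]$. Moreover, $Y'=0$ unless $\gamma$ contains a crossing letter, and the probability of this tends to $0$. Hence, uniformly in $\tau$ and $v$,
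\begin{equation}\label{sharp}
|v\,\pi(h)|\le\left(\frac{\E_\eta[\beta_h^2]\,\FF_j(v)}{m_\eta(\sigma)}\right)^{1/2}+o(1)\sqrt{\FF(v)}.
\end{equation}

\emph{Step 3: choosing $h$.} At $\eta$, the function $Y_w=w\log G$ has conditional mean zero given $y$. We claim that it is an $L^2$-limit of functions $\beta_h$, for test functions $h$. Regard $Y_w$ as a function of $y\gamma$, and approximate it by a test function $f_0$. The function $h_0=f_0-Pf_0$ is regular. Moreover $\beta_{h_0}=f_0(y\gamma)-Pf_0(y)$ is the orthogonal projection of $f_0$ to the functions of conditional mean zero, so it also approximates $Y_w$.

Exhaust the return words by finite sets $\mathcal A_N$. Let $h_N(y)$ be the value of $h_0$ at a fixed past followed by the longest terminal string of $y$ consisting of at most $N$ words from $\mathcal A_N$. The $h_N$ are uniformly regular test functions converging pointwise to $h_0$. By \eqref{decay}, $\beta_{h_N}\to\beta_{h_0}$ boundedly. This proves the claim.

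Now choose a state $\sigma_j$ and such a test function $h_j$ in each $S_j$, and put $\Psi=\sum_jm_\eta(\sigma_j)\pi_j(h_j)$. Note that $\sum_jm_\eta(\sigma_j)\E_\eta[Y_w^2]=\FF_\eta(w)$. By \eqref{response}, applied on the stratum, $w\Psi$ is as close as we like to $\FF_\eta(w)$. By \eqref{sharp} and the Cauchy--Schwarz inequality, $|v\Psi|/\sqrt{\FF(v)}$ exceeds $\sqrt{\FF_\eta(w)}$ by as little as we like near $\eta$. Since $V(\rho)\to V(\eta)$, a multiple of $\Psi$ satisfies (2).
\end{proof}

\begin{proposition}\label{confine}
For every neighborhood $\mathcal U$ of $\bx(\eta)$ in $X$, there are a neighborhood $\mathcal U'$ and $\delta>0$ such that every path in $\HH_d(S)$ from $\{\bx\in\mathcal U'\}$ to $\{\bx\notin\mathcal U\}$ has length at least $\delta$.
\end{proposition}

\begin{proof}
We claim that $\mathcal E$ separates $\bx(\eta)$ from every other nearby point $\bx\in\overline{X^+}$. Suppose that all functions in $\mathcal E$ agree at the two points. Then, for every internal letter $\la$, the ratio $m_\bx(\la)/m_\eta(\la)$ equals $m_\bx(\sigma)/m_\eta(\sigma)$ for a state $\sigma$. So this ratio exceeds a fixed number greater than $(d-2)/(d-1)$, if $\bx$ is close enough.

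Let $c\in\CC$, and let $z$ be joined to $c^+$ by an edge. The box $[z,cz]\times[c^nz,c^{2n}z]$ is a finite union of boxes of internal letters. Its mass is
$$b_n=\left|\log\frac{Z(n)Z(2n-1)}{Z(n-1)Z(2n)}\right|,\qquad Z(n)=\phi_z(\rho(c)^nz).$$
The function $Z$ is an exponential polynomial. If its dominant term has polynomial degree $p$, then $2nb_n\to p$. At $\eta$ we have $p=d-1$, whereas $p\le d-2$ if $\lambda^c(\bx)\ne0$. The bound on the ratios therefore forces $\bx\in X^0$. Since $\PP_\CC$ is positive definite, Proposition \ref{calibration}(2) shows that finitely many functions in $\mathcal E$ immerse $X^0$ near $\eta$. So $\bx=\bx(\eta)$, proving the claim.

We may assume that $\mathcal U$ is a small closed ball. By compactness, there are $\Psi_1,\dots,\Psi_k\in\mathcal E$ and $\delta'>0$ such that $\max_i|\Psi_i-\Psi_i(\eta)|\ge2\delta'$ on $\partial\mathcal U\cap\overline{X^+}$. Let $\mathcal U'$ be the part of $\mathcal U$ where this maximum is less than $\delta'$, and apply Proposition \ref{calibration}(1).
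\end{proof}

\begin{proof}[Proof of Theorem \ref{strata}]
Equivariance and (3) were proved in Section \ref{upper-section}. The point $\iota(\eta)$ is the limit of a ray along which $\bx\to\bx(\eta)$, so Proposition \ref{confine} gives (2). It also shows that $\iota(\eta_n)\to\iota(\eta)$ implies $\eta_n\to\eta$ within a stratum. With \eqref{lipschitz}, this makes $\iota|_{\HH_\CC}$ an embedding.

Suppose that $\iota(\eta)=\iota(\eta')$. By (2), some sequence in $\HH_d(S)$ converges to both $\eta$ and $\eta'$. By the collar lemma of Lee and Zhang \cite{LZ}, two intersecting curves cannot both have Hilbert length tending to $0$. So the multicurve of either limit is exactly the set of simple closed curves whose Hilbert length tends to $0$. Hence $\eta$ and $\eta'$ lie in the same stratum, and they are equal.

Finally, let $\eta',\eta''\in\HH_\CC$ be close to $\eta$. By \eqref{lipschitz} and Proposition \ref{confine}, almost minimizing paths between points far along their rays stay in a small set $\{\bx\in\mathcal U\}$. So for $\Psi$ as in Proposition \ref{calibration}(2),
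$$\dist\big(\iota(\eta'),\iota(\eta'')\big)\ge|\Psi(\eta')-\Psi(\eta'')|.$$
Finitely many such functions immerse the stratum near $\eta$, so $\iota|_{\HH_\CC}$ is locally bi-Lipschitz. Moreover, if a path $\eta_s$ in $\HH_\CC$ is differentiable at $s$, then the metric speed of $\iota(\eta_s)$ at $s$ is exactly $\|\dot\eta_s\|_{\PP_\CC}$. So $\iota$ preserves the length of every path in the stratum, which is (1).
\end{proof}

\section{The gradient of a simple root length}

From now on $d=3$ and $\Gamma=\pi_1(S)$. The curve $\xi^1$ is $C^1$ and strictly convex, with tangent lines $\xi^2$, and $\Phi_y=\det(y,\cdot,\cdot)$. Note that $\ell^2(\gamma)=\ell^1(\gamma^{-1})$.

We first need to control the denominator in Theorem \ref{formula}. The argument is the classical symmetry of helicity.

\begin{lemma}\label{constant}
The function $V$ is constant on $\HH_3(S)$. The functions $V_j$ are constant and proportional to $|\chi(S_j)|$.
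\end{lemma}

\begin{proof}
Given $\rho$ and $\eta$, parametrize $\partial\mathbb H^2$ by the sum of the arc lengths of $\xi^1_\rho,\xi^2_\rho,\xi^1_\eta,\xi^2_\eta$. All four maps are then Lipschitz, and $\Gamma$ acts by bi-Lipschitz maps. The space of positive triples $(y,z,x)$ modulo $\Gamma$ is a closed oriented Lipschitz $3$-manifold, whose $z$-lines are the orbits of the geodesic flow.

Choose an equivariant, nowhere vanishing Lipschitz section $Y$ of the line bundle $\xi^1_\rho(x)$, up to sign, and put $\alpha_\rho=\phi_y(dY)/\phi_y(Y)$. Locally $Y=e^h\hat\xi(x)$, where $\hat\xi$ is a lift of $\xi^1_\rho$ and $h$ is Lipschitz. So
$$\alpha_\rho=dh+\partial_x\log|\phi_y(\hat\xi(x))|\,dx.$$
Thus $\alpha_\rho$ and $d\alpha_\rho$ have bounded coefficients, and $d\alpha_\rho$ is the transverse measure $\omega_\rho$. The integral of $\alpha_\rho$ over the closed orbit of $\gamma$ is $\lambda_1(\rho(\gamma))$. Up to a universal sign, $\int\alpha_\eta\wedge d\alpha_\rho$ is therefore the pairing of $\omega_\rho$ with the length function $\lambda_1\circ\eta$. By Stokes' theorem for flat forms \cite{whitney}, this is symmetric in $\rho$ and $\eta$.

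The pairing of $\omega_\rho$ with $\ell^H_\eta$ is an intersection number, so it is symmetric too. Since $\ell=3\lambda_1-\ell^H$, so is $\langle\omega_\rho,\ell_\eta\rangle$. Hence $V(\eta)/V(\rho)=\II(\rho,\eta)/\II(\eta,\rho)$, and the right side has zero derivative at $\eta=\rho$.

By Proposition \ref{limit}, $\sum V_j$ is constant on each stratum, so each $V_j$ is constant. At a Fuchsian point, $V_j$ is a universal multiple of the hyperbolic area.
\end{proof}

The integral $\FF$ controls $v\log g$ only on average, whereas $\ell(\gamma)$ is determined by a single past. To bridge this gap, we observe that from \emph{any} past the orbit of a point under $\gamma$ is described by finitely many exponentials. A finite difference operator then isolates the leading one.

\begin{proof}[Proof of Theorem \ref{gradient}]
Constants in this proof depend only on $L_0$ and $L_1$. By Theorem \ref{formula} and Lemma \ref{constant}, it suffices to show that $|v\ell(\gamma)|\lesssim\sqrt{\FF(v)}$.

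Choose $\CC$ not containing $\gamma^{\pm1}$. The axis of $\gamma$ is then coded by a periodic sequence, whose period is a primitive word of length $p\ge2$. Let $\sigma_0=(f_0,e_0)$ be a state on the axis, and put $\sigma_k=\gamma^k\sigma_0$ and $I_k=\gamma^kI_{e_0}$. Let $z_k$ be the left endpoint of $\gamma^ke_0$, and let $K_k=[z_k,z_{k+1}]$. For $y\in K_0$ and $k\ge3$, put $q_k(y)=|K_k|_y/|I_3|_y$.

\emph{Step 1.} We claim that
\begin{equation}\label{bessel}
\sum_{k\ge3}\int_{K_0}(v\log q_k)^2\,\omega(dy\times K_k)\le\FF(v).
\end{equation}
For a geodesic in $K_0\times I_3$, read the letters after $\sigma_3$, up to and including the first one which differs from the periodic sequence. Let $Y$ be the sum of $v\log g$ over these letters. Each arc $K_k$ is a union of cylinders of such stopped words, so $v\log q_k$ is the conditional mean of $Y$ given $y$ and given that $x\in K_k$. By Jensen's inequality and orthogonality, the left side of \eqref{bessel} is at most
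$$\sum_{(f,e)}\int_{K_0\times I_e}(v\log g)^2\,d\omega,$$
where $(f,e)$ runs over the states on the axis from $\sigma_3$ onward.

The sets $K_0\times I_e$ give essentially disjoint subsets of the shift space. Indeed, geodesics in $K_0\times I_3$ pass through $\sigma_2$, so on each of these sets the previous $p$ letters are those of the axis. By primitivity, they determine $(f,e)$ up to a power of $\gamma$. Moreover, the translates of $K_0$ by powers of $\gamma$ have disjoint interiors. This proves \eqref{bessel}.

\emph{Step 2.} Put $a=e^{-\ell^1(\gamma)}$ and $b=e^{-\ell^1(\gamma)-\ell^2(\gamma)}$, so that $b\le a^2$. Use the affine chart in which $\rho(\gamma)$ acts by $(s,t)\mapsto(as,bt)$, the point $\gamma^+$ is the origin, and $z_0=(1,1)$. Then $z_k=(a^k,b^k)$, and the limit curve is the graph of a convex function with its minimum at the origin.

Let $y=(s,t)\in K_0$, and let $\varsigma$ be the slope of the curve at $y$. Then $a\le s\le1$, $t\ge b$ and $s/t\le a/b$. Comparing with the chord from $\gamma y$ to $y$ gives
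$$\varsigma\ge\frac ts\cdot\frac{1-b}{1-a}\ge(1+a)\frac ts.$$
Formula \eqref{length} gives
\begin{equation}\label{explicit}
q_k(y)=c(y)\,\frac{a^kN_k}{D_kD_{k+1}},
\end{equation}
where $c(y)$ is independent of $k$, and
\begin{align*}
D_k&=\frac{\phi_y(z_k)}{\phi_y(\gamma^+)}=1-\frac{\varsigma}{\varsigma s-t}\,a^k+\frac1{\varsigma s-t}\,b^k,\\
N_k&=1-\frac st\cdot\frac{1-b}{1-a}\Big(\frac ba\Big)^k+\frac{a-b}{t(1-a)}\,b^k.
\end{align*}
The bounds above imply $|D_k-1|\le3a^{k-2}$ and $|N_k-1|\le2a^{k-1}/(1-a)$. So $D_k,N_k\in[\frac12,2]$ for all $k\ge k_0-1$, where $k_0\ge3$ depends only on $L_0$.

For $y=z_0$, write $D_k=1-Aa^k+Bb^k$. Then $A\ge1$ and $0<B\le1/a$, so
$$D_k^2-D_{k-1}D_{k+1}\ge Aa^{k-1}(1-a)^2-Bb^{k-1}\ge a^{k-1}(1-a)^2-a^{2k-3}.$$
Since $\omega(K_0\times K_k)=\log\big(D_k^2/D_{k-1}D_{k+1}\big)$, we may increase $k_0$ so that $\omega(K_0\times K_{k_0})\gtrsim1$. By \eqref{explicit} and Lemma \ref{conditional}, the measures $\omega(dy\times K_k)$ on $K_0$ are mutually comparable for $k_0\le k\le k_0+53$. So \eqref{bessel} provides one point $y\in K_0$ such that
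\begin{equation}\label{window}
|v\log q_k(y)|\lesssim\sqrt{\FF(v)}\qquad(k_0\le k\le k_0+53).
\end{equation}

\emph{Step 3.} Fix this $y$. Formula \eqref{explicit} holds for all nearby representations, and we differentiate it. The sequence
$$X_k=(v\log q_k)\,N_kD_kD_{k+1}$$
is a linear combination of the sequences $\mu^k$ and $k\mu^k$. Here $\mu$ runs over the $27$ products of one number from $\{1,b/a,b\}$ and two numbers from $\{1,a,b\}$. One of these products is $1$, and the other $26$ are at most $a$. The coefficient of $k\cdot1^k$ is $v\log a=-v\ell(\gamma)$.

Let $T$ be the shift on sequences. The operator $(T-1)\prod_{\mu\ne1}(T-\mu)^2$ has order $53$ and bounded coefficients, and it sends $X_k$ to the constant
$$-v\ell(\gamma)\prod_{\mu\ne1}(1-\mu)^2.$$
By \eqref{window}, $(1-a)^{52}|v\ell(\gamma)|\lesssim\sqrt{\FF(v)}$.
\end{proof}

\section{Distance to the Fuchsian locus}

Let $\bar l$ be the reverse of a geodesic $l$, let $\bar\omega$ be the image of $\omega$ under reversal, and put $\mu=\omega+\bar\omega$. Write $\ell^{\min}=\min(\ell^1,\ell^2)$.

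Fix a non-principal ultrafilter on $\mathbb N$, and take all limits in $n$ along it. Given a sequence $(\rho_n)$ in $\HH_3(S)$, a geodesic is \emph{heavy} if $\omega_{\rho_n}(B)\to\infty$ for each of its neighborhoods $B$. The set $\mathcal Z$ of heavy geodesics is closed and $\Gamma$-invariant. Any compact set whose $\mu_{\rho_n}$-mass tends to infinity meets $\mathcal Z\cup\bar{\mathcal Z}$. We will show that, along a generic ray, the pattern of heavy geodesics survives any bounded perturbation.

\subsection{Heavy geodesics}

\begin{lemma}\label{triple}
There are no heavy geodesics $(y_i,x_i)$, $i=1,2,3$, whose endpoints are distinct and lie in the cyclic order $y_1,y_2,y_3,x_1,x_2,x_3$.
\end{lemma}

\begin{proof}
Otherwise, choose points $y'_0,\dots,y'_3,x'_0,\dots,x'_3$ in cyclic order, with $y_i$ between $y'_{i-1}$ and $y'_i$, and $x_i$ between $x'_{i-1}$ and $x'_i$. The $4\times4$ matrix $M_{ij}=\phi_{y'_i}(x'_j)$ is singular, and its entries may be taken positive. For $i<j$ and $k<l$,
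$$M_{ik}M_{jl}=M_{il}M_{jk}\exp\omega\big([y'_i,y'_j]\times[x'_k,x'_l]\big).$$
So undoing an inversion of a permutation increases the corresponding term of $\det M$. The last step towards the identity multiplies it by $\exp\omega([y'_i,y'_j]\times[x'_i,x'_j])$, which tends to infinity. For large $n$ the diagonal term exceeds the sum of the other $23$, a contradiction.
\end{proof}

Let $q$ be generic. Its flat metric on the universal cover is CAT(0) and Gromov hyperbolic. At a regular point there are three \emph{positive} directions, in which $q(v,v,v)>0$, and they make angles of $2\pi/3$. Let $\Lambda$ be the set of geodesics represented by straight lines in positive directions which avoid the zeros. Let $\Lambda'\supset\Lambda$ be the set of geodesics represented by flat geodesics all of whose segments have positive direction. Replacing $q$ by $-q$ reverses both sets.

\begin{lemma}\label{rigid}
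If $\mathcal Z$ meets $\Lambda'$, then $\Lambda\subset\mathcal Z\subset\Lambda'$. In that case $\mathcal Z$ contains no periodic geodesic, and $\mathcal Z\ne\bar{\mathcal Z}$.
\end{lemma}

\begin{proof}
There are no saddle connections in positive directions, so any element of $\Lambda'$ contains a positive ray which avoids the zeros. The triple cover on which $q$ is a cube is connected, and the positive directions define a translation flow on it without saddle connections. This flow is minimal \cite{keane}. So translates of the ray approximate arbitrarily long segments of every line in $\Lambda$, and $\Lambda\subset\mathcal Z$.

Suppose that a flat geodesic representing $l\in\mathcal Z$ has a segment whose direction is not positive. This direction lies strictly inside a sector of angle $2\pi/3$ bounded by two positive directions. Through all but countably many points of the segment, the lines in these two directions belong to $\Lambda$. The six rays from such a point have distinct endpoints, in the same cyclic order as their directions. This contradicts Lemma \ref{triple}.

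So every flat representative of every heavy geodesic consists of positive segments. This excludes periodic geodesics, which would contain a saddle connection or lie in a cylinder, and it excludes the reverses of lines in $\Lambda$.
\end{proof}

We say that $(\rho_n)$ has \emph{type $q$} if $\mathcal Z\cup\bar{\mathcal Z}$ meets $\Lambda'$. By Lemma \ref{rigid}, applied to $q$ or $-q$, the set $\mathcal Z\cup\bar{\mathcal Z}$ then lies in $\Lambda'\cup\bar\Lambda'$ and contains no periodic geodesic. A sequence of Fuchsian representations has $\omega=\bar\omega$, so it is never of type $q$.

\subsection{Short curves}
Fix a multicurve $\CC$ and its lamination. The next lemma is a volume argument in the style of Bers.

\begin{lemma}\label{short}
There is $L=L(S)$ with the following property. If $\rho\in\HH_3(S)$ and $f<e$ are edges with distinct endpoints and $\mu(J_f\times I_e)\ge1$, then some primitive $\gamma$ with axis in $J_f\times I_e$ has $\ell^{\min}_\rho(\gamma)\le L$.
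\end{lemma}

\begin{proof}
As $e$ moves forward, the mass of $J_f\times I_e$ splits in two at each triangle, varies continuously across closed leaves, and tends to $0$ as $I_e$ shrinks to a point. So we can shrink the box to $B=J\times I=J_f\times I_{e'}$, with $e'$ an edge and $\frac12\le\mu(B)\le1$. Passing to the contragredient exchanges $\omega$ with $\bar\omega$ and $\ell^1$ with $\ell^2$, so we may assume that $\omega(B)\ge\frac14$.

By \eqref{length}, the density of $|\cdot|_y$ at $x$ is $|\phi_x(y)|/\phi_y(x)^2$, up to a function of $x$ and a function of $y$. So for $y,y'\in J$, the ratio of the densities of $|\cdot|_y$ and $|\cdot|_{y'}$ varies over $I$ by a factor of at most $e^{2\omega(B)+\bar\omega(B)}\le e^2$.

Let $T=4V+1$. The set of geodesics $(y,x)\in B$, together with scales for which $1\le|I|_y\le e^T$, has volume greater than $V$. So it overlaps its translate by some $\gamma\ne1$ in positive measure. Edges do not cross, so after inverting $\gamma$ if necessary we have $\gamma I\subset I$. Then $\gamma^+\in I$, which rules out $\gamma J\subset J$. So $\gamma J\supset J$ and $\gamma^-\in J$. At a point $y$ of the overlap,
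$$e^{-T}\le\frac{|\gamma I|_y}{|I|_y}\le e^2\,\frac{|\gamma I|_{\gamma^-}}{|I|_{\gamma^-}}=e^{2-\ell(\gamma)}.$$
Take $L=T+2$, and replace $\gamma$ by its primitive root.
\end{proof}

By Theorem \ref{gradient}, applied to $\gamma$ and $\gamma^{-1}$ on the interval $[L,L+1]$, there is $\delta_0>0$ such that for all primitive $\gamma$,
\begin{equation}\label{persist}
\ell^{\min}_\rho(\gamma)\le L\ \text{ and }\ \dist(\rho,\rho')\le\delta_0\quad\Longrightarrow\quad\ell^{\min}_{\rho'}(\gamma)\le L+1.
\end{equation}

\begin{proposition}\label{step}
If $(\rho_n)$ has type $q$ and $\dist(\rho_n,\rho'_n)\le\delta_0$, then $(\rho'_n)$ has type $q$.
\end{proposition}

\begin{proof}
Let $\mathcal Z$ and $\mathcal Z'$ be the two heavy sets, and choose $l\in\mathcal Z$. No endpoint of $l$ is fixed by a non-trivial element, since translates of $l$ would then accumulate on a periodic geodesic. So $l$ has a neighborhood basis consisting of boxes $J_f\times I_e$ bounded by edges. Lemma \ref{short} gives primitive elements $\gamma_n$ with $\ell^{\min}_{\rho_n}(\gamma_n)\le L$, whose axes converge to $l$. Since $l$ is not periodic, the lengths of the $\gamma_n$ in a fixed hyperbolic metric tend to infinity. By \eqref{persist}, $\ell^{\min}_{\rho'_n}(\gamma_n)\le L+1$.

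Fix $R>0$. Cut one period of the axis of $\gamma_n$ by perpendicular chords, at distances between $R$ and $2R$. Consecutive chords define boxes $B_{n,i}$, whose number tends to infinity. Applying \eqref{hopf} to $\gamma_n$ or $\gamma_n^{-1}$, for both representations, gives
$$\prod_i\tanh\Big(\tfrac14\mu_{\rho_n}(B_{n,i})\Big)\tanh\Big(\tfrac14\mu_{\rho'_n}(B_{n,i})\Big)\ge e^{-2L-1}.$$
So we can choose $i=i(n)$ for which both masses tend to infinity.

Translate these boxes so that the midpoints of the corresponding segments lie in a fixed compact set. They converge to a box $B_R$, which meets both $\mathcal Z\cup\bar{\mathcal Z}$ and $\mathcal Z'\cup\bar{\mathcal Z}'$. As $R\to\infty$, a subsequence of the $B_R$ shrinks to a single geodesic. It lies in both of these closed sets, and the first is contained in $\Lambda'\cup\bar\Lambda'$. So $(\rho'_n)$ has type $q$.
\end{proof}

\subsection{Rays of cubic differentials}
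We use the following theorem of Loftin, Tamburelli and Wolf \cite{LTW}, see also Reid \cite{reid}. For every $\gamma$, the quantity $s^{-1/3}\lambda_1(\rho_s(\gamma))$ converges, as $s\to\infty$, to a universal multiple of the integral of $\max_j\operatorname{Re}\zeta_j$ along the flat geodesic of $\gamma$. Here $\zeta_1,\zeta_2,\zeta_3$ are the cube roots of $q$, up to an overall sign which will not matter.

\begin{proof}[Proof of Theorem \ref{unbounded}]
We have
$$\max_j\operatorname{Re}\zeta_j-\min_j\operatorname{Re}\zeta_j=\tfrac{\sqrt3}2\sum_j|\operatorname{Im}\zeta_j|.$$
So $s^{-1/3}\ell^H_{\rho_s}(\gamma)$ converges to a multiple of the total transverse measure of the lines in $\Lambda\cup\bar\Lambda$ which cross the flat geodesic of $\gamma$. This is the intersection number of $\gamma$ with the symmetric current $\mu_q$ given by these lines and their transverse measure (compare \cite{DLR}).

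Symmetric currents with bounded intersection with a filling multicurve form a compact set \cite{bonahon}, and a symmetric current is determined by its intersection numbers with closed curves \cite{otal}. So $s^{-1/3}\mu_{\rho_s}$ converges to a positive multiple of $\mu_q$. The support of $\mu_q$ meets $\Lambda$. Hence $(\rho_{s_n})$ has type $q$ whenever $s_n\to\infty$.

Suppose that, for some such sequence, each $\rho_{s_n}$ is joined to a Fuchsian representation by a path of length at most $D$. Cut each path into $\lceil D/\delta_0\rceil$ pieces of length at most $\delta_0$. Applying Proposition \ref{step} this many times, we find a sequence of Fuchsian representations of type $q$, which is impossible. The last assertion of the theorem follows because the Fuchsian locus is invariant under the mapping class group.
\end{proof}

\end{document}
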